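\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\tX}{\widetilde{X}}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conjecture}[thm]{Conjecture}

\begin{document}

\title[Symplectic singularities and quasi-lisse vertex algebras]
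{Symplectic singularities related to quasi-lisse vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the singularities of the associated variety $X_V$ of a quasi-lisse
vertex operator superalgebra $V$ of CFT type. We prove that the
normalization of $X_V$ has symplectic singularities. We also prove that
$X_V$ is unibranch at every point if $V$ is self-dual, so that $X_V$ is
homeomorphic to a conical symplectic singularity. For such $V$, we show
moreover that the pairing of the Whittaker vectors attached to two general
points of $X_V$ converges.
\end{abstract}

\maketitle

\section{Introduction}
The reduced spectrum of Zhu's $C_2$-algebra \cite{Zhu} of a vertex operator
algebra $V$ is a Poisson variety $X_V$, called the associated variety
\cite{A1}. Following \cite{AK}, $V$ is said to be quasi-lisse if $X_V$ has
finitely many symplectic leaves. Much of the interest in this class comes
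from the conjecture of Beem and Rastelli \cite{BR} (see \cite{A3} also) that
the Higgs branch of a four dimensional $N=2$ superconformal field theory is
the associated variety of its vertex algebra. Higgs branches are expected to
be symplectic singularities in the sense of Beauville \cite{Be}. Our subject
is the question whether the axioms of a quasi-lisse vertex algebra already
force $X_V$ to be a symplectic singularity.

The question has two parts. The first concerns the normalization of $X_V$.
Kaledin \cite{Ka1} proved that a symplectic singularity has finitely many
leaves, but the converse fails, as the cone over an elliptic curve shows.
The second concerns the difference between $X_V$ and its normalization. The
variety $X_V$ need not be normal (see Remark \ref{rmk:G2}), so the most one
can ask is that it has a single branch at each point. This is much stronger
than irreducibility. For instance, every nilpotent orbit closure is
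irreducible, while many of them have branches.

To our knowledge, the answers in the literature depend on first computing
$X_V$. For an admissible affine vertex algebra, $X_V$ is a nilpotent orbit
closure \cite{A2}, whose normalization is a symplectic singularity by
\cite{Pa}. Arakawa and Moreau \cite{AM} checked case by case that the orbit
closures then known to occur have no branches. Further associated varieties
have been determined recently in \cite{ADS, AFM}. In this paper, we answer
both parts without computing $X_V$. The normalization has symplectic
singularities for every quasi-lisse $V$ (Theorem \ref{thm:main1}). If $V$ is
self-dual, then the normalization map is a homeomorphism (Theorem
\ref{thm:main2}).

Part of the method resembles the work of Dong, Lam and Yamada \cite{DLY} on
parafermion algebras. They turn null fields into two systems of polynomial
equations, an inhomogeneous one for Zhu's algebra and a homogeneous one for
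the $C_2$-algebra. The homogeneous system has only the trivial solution,
which gives finiteness. Explicitly constructed modules then supply
solutions of the inhomogeneous system. Two similar systems arise here, with a pair
of points $x, y \in X_V$ in place of the top level of a module. Symplectic
geometry takes the place of their Gr\"obner basis calculations.

This paper is arranged in the following way. In Section \ref{Sect:normal},
we show that a normal cone with finitely many leaves and a bracket of weight
$-1$ has symplectic singularities. The proof compares the weight of the
volume form of the cone with that of a smaller leaf. At the vertex of a cone,
weight arguments of this kind are classical \cite{Wa}.

In Section \ref{Sect:lines}, we introduce two kinds of polynomial curves in
$X_V$, which we call half lines and twistor lines. The latter name is
borrowed from hyperk\"ahler geometry \cite{HKLR}. Using the pull-back of
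reflexive forms due to Kebekus \cite{Ke}, we show that two half lines which
start from general points and have the same end point are constant.

In Section \ref{Sect:null}, we attach Whittaker vectors to $x$ and $y$ and
consider their pairing $F(x,y;s)$. For the Virasoro algebra such pairings
were introduced by Gaiotto \cite{Ga}. It turns out that the two systems of
equations given by the null fields describe twistor lines and pairs of half
lines. We deduce that $F$ converges and that the singularities of its Borel
transform come from twistor lines. The passage from finite generation to
differential equations is modeled on \cite{Zhu}.

In Section \ref{Sect:branch}, we let $y$ tend to an arbitrary point of $X_V$
along one of its branches. The limit of the Borel transform does not depend
on the branch, whereas the position of a singularity determines the branch.
Hence there is only one. Section \ref{Sect:affine} deals with affine vertex
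algebras and $W$-algebras.

Self-duality is needed to define $F$, and we have not been able to remove it
from Theorem \ref{thm:main2}. It implies simplicity. A simple vertex
operator algebra of CFT type is self-dual if and only if $L(1)V_1 = 0$
\cite{L1}.

We follow the notation of \cite{LL}. Throughout, $V = \oplus_{n \in
\frac{1}{2}\Z_{\ge 0}} V_n$ is a vertex operator superalgebra over $\C$ with
$V_0 = \C\1$. No relation between parity and weight is assumed. Homogeneous
elements are homogeneous for both. We write $Y(v,z) = \sum_n v_n z^{-n-1}$
and $v(n) = v_{n + \wt v - 1}$, so that $v(n)$ lowers weights by $n$. Let
$C_2(V)$ be the span of the vectors $b_{-2}c$. Then $R_V = V/C_2(V)$ is a
Poisson superalgebra, with product and bracket induced by $b_{-1}c$ and
$b_0c$. We assume that $R_V$ is finitely generated, which is part of the
definition of quasi-lisse. The function on $X_V = \Spec (R_V)_{\mathrm{red}}$
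defined by $v \in V$ is denoted by $\bar v$. It is $0$ if $v$ is odd.

\section{$X_V$ and its normalization}\label{Sect:normal}
Let $A = \oplus_{d \in \frac{1}{2}\Z_{\ge 0}} A_d$ be a finitely generated
reduced Poisson algebra with $A_0 = \C$ and $\{A_d, A_e\} \subset
A_{d+e-1}$, and let $X = \Spec A$. We let $t \in \C$ act on $X$ by $a(t
\cdot x) = t^{2\wt a}a(x)$. An irreducible closed $\C^\times$-stable Poisson
subvariety of $X$ is called a stratum. We say that $X$ is a holonomic cone
if the bracket is generically nondegenerate on every stratum. A stratum is a
union of symplectic leaves, so $X_V$ is a holonomic cone if $V$ is
quasi-lisse.

The irreducible components of a closed $\C^\times$-stable Poisson subscheme
are strata. For a stratum $Y$ of a holonomic cone, let $Y^\circ$ be the set
of smooth points of $Y$ at which the bracket is nondegenerate. Its
complement in $Y$ is a finite union of smaller strata. Set $\xi_a = \{a,
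\,\cdot\,\}$. The symplectic form $\sigma_Y$ on $Y^\circ$ is normalized by
\begin{equation}\label{eq:sigma}
\sigma_Y(\xi_a, \,\cdot\,) = -da.
\end{equation}
It has weight $1$. Thus the volume form $\Omega_Y = \sigma_Y^m$ has weight
$m$, where $\dim Y = 2m$.

The bracket and the grading extend to the normalization $\nu : \hY \to Y$
\cite{Ka2}. A stratum of $\hY$ is finite over a stratum of $Y$. Hence $\hY$
is again a holonomic cone.

Recall that a normal variety with a symplectic form on its smooth locus has
symplectic singularities if the form extends to a regular form on a
resolution \cite{Be}. By \cite[Theorem 6]{Na}, this holds if and only if the
singularities are rational Gorenstein. We always use the functorial
resolution, to which group actions and vector fields lift
\cite[Section 4]{GKK}.

\begin{lem}\label{lem:weights}
Let $X$ be an irreducible holonomic cone with resolution $\tX$. Then
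$H^i(\tX, \CO)$ has only nonnegative weights for every $i$.
\end{lem}

\begin{proof}
The action $\C^\times \times \tX \to \tX$ covers a morphism $\A^1 \times X
\to X$. Hence it extends to a morphism $Q \to \tX$, where $Q$ is smooth and
$Q \to \A^1 \times \tX$ is proper and an isomorphism over $\C^\times \times
\tX$. We have $H^i(Q,\CO) = \C[t] \otimes H^i(\tX,\CO)$. The pull-back of a
class $c$ of weight $d$ is $t^{2d} \otimes c$. Thus $d \ge 0$ if $c \ne 0$.
\end{proof}

\begin{prop}\label{prop:cone}
The normalization of an irreducible holonomic cone has canonical Gorenstein
singularities. They are symplectic singularities.
\end{prop}

\begin{proof}
We use induction on the dimension $2n$. We may assume that $X = \Spec A$ is
normal. On the smooth locus, the bracket can degenerate only along a
divisor, whose components would give strata of odd dimension. Hence
$X^\circ$ is the whole smooth locus and $\Omega_X$ trivializes the canonical
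sheaf. Let $\pi : \tX \to X$ be the resolution and write
\begin{equation*}
H^0(\tX, \omega_{\tX}) = J\,\Omega_X
\end{equation*}
with a nonzero graded ideal $J$ of $A$. The fields $\xi_a$ lift to $\tX$ and
preserve $\Omega_X$, so $J$ is a Poisson ideal. It suffices to show that $J
= A$. Indeed, the singularities are then canonical, hence rational
\cite[Theorem 5.22]{KM} and Gorenstein.

Suppose $J \ne A$. Let $Y$ be a component of $\Spec A/J$ of maximal
dimension. It is a stratum, of dimension $2m < 2n$. Let $\omega_X^\bullet$
be the dualizing complex with its natural equivariant structure, and set
\begin{equation*}
\CD^i(M) = \Ext_A^{-i}(M, \omega_X^\bullet)
\end{equation*}
for a finitely generated graded module $M$. This is a graded module, and it
vanishes for $i > \dim M$. Hence $\CD^{2m}(\C[Y]) \to \CD^{2m}(A/J)$ is
injective. We also have an exact sequence
\begin{equation}\label{eq:exact}
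\CD^{2m+1}(J) \longrightarrow \CD^{2m}(A/J) \longrightarrow \CD^{2m}(A).
\end{equation}

By the Grauert--Riemenschneider theorem \cite[Corollary 2.68]{KM},
$H^i(\tX, \omega_{\tX}) = 0$ for $i > 0$. Grothendieck duality for $\pi$
therefore gives
\begin{equation*}
\CD^{2m+1}(J\,\Omega_X) \cong H^{2n-2m-1}(\tX, \CO).
\end{equation*}
Since $\Omega_X$ has weight $n$, Lemma \ref{lem:weights} shows that all
weights of $\CD^{2m+1}(J)$ are at least $n$. By \eqref{eq:exact}, the map
\begin{equation}\label{eq:trace}
\CD^{2m}(\C[Y]) \longrightarrow \CD^{2m}(A)
\end{equation}
is injective in weights less than $n$.

Choose an irreducible closed subvariety of $\tX$ which maps generically
finitely onto $Y$, and let $T$ be a resolution of it. By the induction
hypothesis, $\Omega_Y$ is regular on a resolution of $Y$. Hence it pulls
back to a regular form on $T$. Let $\eta \in \CD^{2m}(\C[Y])$ be the trace
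of this form. Generically $\eta$ is $\deg(T/Y)\,\Omega_Y$, and the canonical
module $\CD^{2m}(\C[Y])$ is torsion free over $\C[Y]$. Thus $\eta$ is a
nonzero element of weight $m < n$.

Now \eqref{eq:trace} is the trace map of $Y \to X$, and $T \to X$ factors
through $\tX$. Since traces are compatible with composition, the image of
$\eta$ in $\CD^{2m}(A)$ comes from
\begin{equation*}
H^{-2m}(\tX, \omega_{\tX}[2n]) = H^{2n-2m}(\tX, \omega_{\tX}) = 0.
\end{equation*}
This contradicts the injectivity of \eqref{eq:trace} in weight $m$.
\end{proof}

Applying the proposition to the strata of $X_V$, we arrive at our first
theorem. It requires neither simplicity nor self-duality.

\begin{thm}\label{thm:main1}
Let $V$ be quasi-lisse. Then the normalization of $X_V$ has symplectic
singularities, and so does the normalization of every stratum of $X_V$. In
particular, these varieties are Gorenstein with rational singularities.
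\end{thm}

\section{Liouville form $\theta$ and lines in $X_V$}\label{Sect:lines}
Let $X = \Spec A$ be a holonomic cone and let $E$ be the Euler field, $E(a) =
(\wt a)a$. For a stratum $Y$, the Liouville form on $Y^\circ$ is $\theta_Y =
\sigma_Y(E, \,\cdot\,)$. It satisfies
\begin{equation}\label{eq:theta}
d\theta_Y = \sigma_Y, \qquad \theta_Y(E) = 0, \qquad \theta_Y(\xi_a) = E(a).
\end{equation}

Let $T$ be a smooth irreducible variety and $\phi : T \to X$ a morphism.
There is a smallest stratum $Y$ containing $\phi(T)$, and $\phi(T)$ meets
$Y^\circ$. Hence $\theta_\phi = \phi^*\theta_Y$ is a rational form on $T$.

We need the following result of Kebekus \cite[Theorems 1.3 and 5.2]{Ke}.
Forms defined on the smooth locus can be pulled back along an arbitrary
morphism between varieties with log terminal singularities, even if its
image lies in the singular locus. This pull-back respects composition and
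agrees with the usual one wherever the latter is defined.

\begin{lem}\label{lem:theta}
$(1)$ The form $\theta_\phi$ is regular on $T$.

$(2)$ $\psi^*\theta_\phi = \theta_{\phi\psi}$ for every morphism $\psi : T'
\to T$ from a smooth irreducible variety.
\end{lem}

\begin{proof}
Since $T$ is normal and $\phi(T)$ meets $Y^\circ$, the map $\phi$ lifts to
$\hat\phi : T \to \hY$. The result of Kebekus applies to $\hY$ by
Proposition \ref{prop:cone}. Thus $\theta_\phi = \hat\phi^*\theta_{\hY}$ is
regular, which is (1).

For (2), let $Y'$ be the smallest stratum of $\hY$ containing
$\hat\phi\psi(T')$. Then $Y'' = \nu(Y')$ is the smallest stratum containing
$\phi\psi(T')$, and the open set $U = Y'^\circ \cap \nu^{-1}(Y''^\circ)$ of
$Y'$ meets $\hat\phi\psi(T')$. Hence it suffices to prove that the pull-back
$\theta'$ of $\theta_{\hY}$ to $U$ is $\nu^*\theta_{Y''}$. The fields
$\xi_a$, $a \in A$ generically span the tangent spaces of $U$. By
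\eqref{eq:theta}, we only have to show that $\theta'(\xi_a) = E(a)$.

Let $\pi$ be the resolution of $\hY$, and let $\tilde\theta$ and
$\tilde\xi_a$ be the lifts of $\theta_{\hY}$ and $\xi_a$. They are regular,
and $\tilde\theta(\tilde\xi_a) = \pi^*E(a)$ by continuity. Choose a
component of $\pi^{-1}(Y')$ which dominates $Y'$, and a smooth dense open
subset $N$ of it which maps into $U$. The field $\tilde\xi_a$ preserves the
ideal of $\pi^{-1}(Y')$, so it is tangent to $N$. The composition law gives
$\tilde\theta|_N = (\pi|_N)^*\theta'$. Evaluating both sides on
$\tilde\xi_a$, we obtain $\theta'(\xi_a) = E(a)$.
\end{proof}

Let $r = 1$ or $2$. We consider morphisms $\gm : \A^1 \to X$, $u \mapsto
\gm(u)$ such that
\begin{equation*}
\deg(a \circ \gm) \le r \wt a \quad \text{for all homogeneous } a \in A.
\end{equation*}
We call $\gm$ a half line if $r = 1$ and a twistor line if $r = 2$. The lines
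of either kind form an affine variety. The map
\begin{equation*}
\gm^\dagger(t) = t \cdot \gm(t^{-2/r})
\end{equation*}
extends to $t = 0$. We set $\gm(\infty) = \gm^\dagger(0)$ and say that $\gm$
goes from $\gm(0)$ to $\gm(\infty)$. Thus $a(\gm(\infty))$ is the
coefficient of $u^{r \wt a}$ in $a \circ \gm$.

Let $\Gamma : T \times \A^1 \to X$ be a family of such lines, with $T$
smooth and irreducible. Let $p = \Gamma(\,\cdot\,,0)$ and $q =
\Gamma(\,\cdot\,,\infty)$. By Lemma \ref{lem:theta}, we have a finite sum
\begin{equation*}
\theta_\Gamma = \sum_{j \ge 0} u^j(\beta_j + l_j\,du), \qquad \beta_0 =
\theta_p,
\end{equation*}
where the $\beta_j$ are forms and the $l_j$ are functions on $T$. The maps
$\Gamma$ and $\Gamma^\dagger$ determine the same stratum. Its Liouville form
has weight $1$ and vanishes on $E$, so that
\begin{equation*}
\theta_{\Gamma^\dagger} = \sum_{j \ge 0} t^{2-2j/r} \Big( \beta_j -
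\frac{2}{r}\, t^{-1-2/r}\, l_j\,dt \Big).
\end{equation*}
By Lemma \ref{lem:theta} again, this form is regular at $t = 0$ and
restricts there to $\theta_q$. For half lines it follows that
\begin{equation}\label{eq:half}
\theta_\Gamma = \theta_p + u\,\theta_q.
\end{equation}
For twistor lines it follows that
\begin{equation}\label{eq:twistor}
\begin{split}
\theta_\Gamma &= \theta_p + u\beta_1 + u^2\theta_q + \tfrac{1}{2}S\,du,\\
\theta_{\Gamma^\dagger} &= \theta_q + t\beta_1 + t^2\theta_p -
\tfrac{1}{2}S\,dt,
\end{split}
\end{equation}
where $S = 2l_0$. In particular, a single twistor line has $\theta_\gm =
\frac{1}{2}S(\gm)\,du$ for a number $S(\gm)$, which we call its action. The
function $S$ in \eqref{eq:twistor} is the action of the members of the
family.

\begin{prop}\label{prop:lines}
$(1)$ Let $X_1$ and $X_2$ be irreducible components of $X$, possibly equal.
For general $(x,y) \in X_1 \times X_2$, any half lines $\gm_1$, $\gm_2$ with
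$\gm_1(0) = x$, $\gm_2(0) = y$ and $\gm_1(\infty) = \gm_2(\infty)$ are
constant maps.

$(2)$ Let $X$ be irreducible, and let $\Gamma$ be a family of twistor lines
such that $(p,q)$ is an \'etale map to $X^\circ \times X^\circ$. Regard $S$
locally as a holomorphic function of $(x,y)$. Then the member $\gm$ from $x$
to $y$ satisfies $\gm'(0) = \xi_{S(\cdot,y)}(x)$.
\end{prop}

\begin{proof}
We begin with (1). Consider the variety of pairs of half lines with
$\gm_i(0) \in X_i$ and $\gm_1(\infty) = \gm_2(\infty)$. Let $T$ be the smooth
locus of a component which dominates $X_1 \times X_2$. It is enough to show
that the two families $\Gamma_1$, $\Gamma_2$ over $T$ consist of constant
maps. They have starting points $p_1$, $p_2$ and a common end point $q$. The
closure of the image of $\Gamma_i$ is irreducible and contains $X_i$, so it
is $X_i$. Differentiating \eqref{eq:half}, we get
\begin{equation}\label{eq:contract}
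\sigma_{X_i}\big(\partial_u\Gamma_i, \, d\Gamma_i(\,\cdot\,)\big) = \theta_q
\end{equation}
wherever $\Gamma_i$ takes values in $X_i^\circ$.

Setting $u = 0$, we see that $\theta_q$ vanishes on $\ker dp_1$ and on $\ker
dp_2$ at a general point of $T$. These two subspaces span the tangent space,
for $(dp_1,dp_2)$ is surjective there. Hence $\theta_q = 0$. Since
$d\Gamma_i$ is generically surjective, \eqref{eq:contract} now gives
$\partial_u\Gamma_i = 0$.

We turn to (2). Differentiating \eqref{eq:twistor} and setting $u = 0$ and $t
= 0$, we obtain
\begin{align*}
\sigma_X\big(\gm'(0), dp(\,\cdot\,)\big) &= \beta_1 - \tfrac{1}{2}dS,\\
\sigma_X\big((\gm^\dagger)'(0), dq(\,\cdot\,)\big) &= \beta_1 +
\tfrac{1}{2}dS.
\end{align*}
On $\ker dq$ the second form vanishes, so the first equals $-dS$. The
assertion follows from \eqref{eq:sigma}.
\end{proof}

\section{Null fields and Whittaker vectors}\label{Sect:null}
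In this section and the next, $V$ is quasi-lisse and self-dual, and $X =
X_V$. Self-duality means that $V$ has a nondegenerate even bilinear form
with $(\1,\1) = 1$ such that
\begin{equation}\label{eq:invariance}
(b(n)v, v') = \pm\, e^{\pi\sqrt{-1}\wt b} \sum_{j \ge 0} \frac{1}{j!}
\big(v, (L(1)^jb)(-n)v'\big).
\end{equation}
The sign depends on the parities and is $+$ if $b$ is even. Distinct weight
spaces are orthogonal.

Fix $x, y \in X$. Define a functional $\lambda_x$ on $V$ and a vector $w_y
\in \prod_n V_n$ by
\begin{equation*}
\lambda_x(v) = \bar v(x), \qquad (w_y, v) = e^{-\pi\sqrt{-1}\wt v}\,\bar
v(y).
\end{equation*}
We have $b_{-j}V \subset C_2(V)$ for $j \ge 2$. Together with
\eqref{eq:invariance}, this shows that $\lambda_x$ and $w_y$ are Whittaker
vectors. That is, if $\wt b = \Delta$ and $n > \Delta$, then
\begin{equation}\label{eq:Whittaker}
\begin{aligned}
\lambda_x\, b(-n) &= 0, &\qquad \lambda_x\, b(-\Delta) &= \bar
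b(x)\lambda_x,\\
b(n)w_y &= 0, & b(\Delta)w_y &= \bar b(y)w_y.
\end{aligned}
\end{equation}
Their pairing is the formal series
\begin{equation*}
F(x,y;s) = \lambda_x\big(s^{2L(0)}w_y\big) = \sum_{k \ge 0} F_k(x,y)s^k.
\end{equation*}
Here $F_0 = 1$, and $F_k$ is a regular function on $X \times X$ of weight
$k/2$ in each variable. The Borel transform of a series $g = \sum_{k \ge 0}
g_ks^k$ is $\hat g = \sum_{k \ge 0} k!\,g_k\zeta^{-k-1}$. We denote that of
$F$ by $G(x,y;\zeta)$.

By a word we mean an expression
\begin{equation*}
\bu = b^1(n_1) \cdots b^k(n_k) \mid c^1(m_1) \cdots c^l(m_l)
\end{equation*}
with homogeneous $b^i, c^j \in V$. The bar is ignored when $\bu$ acts as an
operator. Set
\begin{equation*}
d(\bu) = \sum_i \wt b^i + \sum_j \wt c^j, \qquad e(\bu) = d(\bu) + \sum_i
n_i - \sum_j m_j.
\end{equation*}
Note that $e(\bu)$ is an integer.

We need two normalizations of matrix elements, one for $s = \infty$ and one
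for $s = 0$. Let $\kappa = s$ or $\kappa = 1$, and let $\Lambda =
\C[\kappa^{-1}, s/\kappa]$. Thus $\Lambda$ is $\C[s^{-1}]$ or $\C[s]$,
respectively. Define
\begin{equation*}
\la \bu \ra = \lambda_x\big(s^{L(0)}\,\bu\, s^{L(0)}w_y\big), \qquad [\bu] =
(s/\kappa)^{e(\bu)}s^{-d(\bu)}\la \bu \ra \in \C((s)).
\end{equation*}
Let $\CH_e$ be the $\Lambda$-span of all $[\bu]$ with $e(\bu) \le e$, and
let $\CH = \bigcup_e \CH_e$. The empty word gives $F \in \CH$.

The commutator formula and the iterate formula \cite[(3.1.9),
(3.1.12)]{LL} lead to the following rules.

(i) For $j \ge 0$, a factor $(b_{-j-1}c)(n)$ may be replaced by a linear
combination of products of $b(n')$ and $c(n'')$ with $n' + n'' = n$. This
lowers both $d$ and $e$ by $j$. If $j = 0$, each pair $(n',n'')$ occurs
once, as $b(n')c(n'')$ or in the opposite order with the parity sign.

(ii) Adjacent factors $b(m)$, $c(n)$ on the same side of the bar may be
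exchanged, with the parity sign. The correction terms contain $(b_{j-1}c)(m+n)$
with $j \ge 1$, and have both $d$ and $e$ lowered by $j$.

(iii) A factor $b(n)$ next to the bar may cross it to the right if $n \ge 0$,
and to the left if $n \le 0$. The new word $\bu'$ has $e(\bu') = e(\bu) -
2|n|$, and $[\bu] = (s/\kappa)^{2|n|}[\bu']$.

(iv) A factor $b(-n)$ at the left end of the left side gives $0$ if $n > \wt
b$. If $n = \wt b$, it may be removed from $[\bu]$ in exchange for the scalar
$\bar b(x)$. The same holds for $b(n)$ at the right end of the right side,
with $\bar b(y)$.

In (i) and (ii), a word whose $d$ and $e$ have been lowered by $j$ enters
the expression for $[\bu]$ with a factor $\kappa^{-j}$. Only finitely many
terms in (i) contribute. Indeed, for fixed products $\bu'$, $\bu''$ of
operators, \eqref{eq:Whittaker} and the commutator formula show that
$\lambda_xs^{L(0)}\bu'b(-n) = 0$ and $b(n)\bu''s^{L(0)}w_y = 0$ for large
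$n$.

Choose homogeneous vectors $a^1, \ldots, a^N$ of positive weights $\Delta_1,
\ldots, \Delta_N$ whose images generate $R_V$. They strongly generate $V$
\cite{L2}. Let $\CP$ be the free supercommutative algebra on the variables
\begin{equation*}
\al^i_n, \qquad n \in \Z + \Delta_i, \quad |n| < \Delta_i,
\end{equation*}
where $\al^i_n$ has the parity of $a^i$ and degree $\Delta_i - |n|$. We also
put
\begin{equation*}
\al^i_{-\Delta_i} = \bar a^i(x), \qquad \al^i_{\Delta_i} = \bar a^i(y),
\qquad \al^i_n = 0 \quad \text{for } |n| > \Delta_i.
\end{equation*}

Fix an order of the variables in which $n$ is nondecreasing. To an ordered
monomial $\mu$ we attach a word $\bu_\mu$ by replacing $\al^i_n$ with
$a^i(n)$ and placing the bar after the factors with $n \le 0$. Then
$e(\bu_\mu) = \deg \mu$. Let $\Phi : \CP \to \CH$ be the linear map with
$\Phi(\mu) = [\bu_\mu]$.

Conversely, let $\bu$ be any word in the operators $a^i(n)$. Let $\bar\bu \in
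\CP$ be the product of the corresponding $\al^i_n$, and let $e_0(\bu)$ be
the sum of the numbers $\Delta_i - |n|$. Then $e_0(\bu) \le e(\bu)$. Using
(ii) and (iii), we move the factors with $n \le 0$ to the left side and the
others to the right side. Using (ii) and (iv), we then remove the factors
with $|n| \ge \Delta_i$ and order the rest. The result is
\begin{equation}\label{eq:normal-form}
[\bu] \equiv (s/\kappa)^{e(\bu)-e_0(\bu)}\,\Phi(\bar\bu)
\pmod{\kappa^{-1}\CH_{e(\bu)-1}}.
\end{equation}
All correction terms have smaller $d$. By (i), an arbitrary word can be
expanded in words in the $a^i(n)$ without increasing $d$ or $e$. Induction on
$d$ now gives
\begin{equation}\label{eq:span}
\CH_e = \Lambda\,\Phi(\CP_{\le e}).
\end{equation}
In particular, each $\CH_e$ is a finitely generated $\Lambda$-module.

Let $P$ be a homogeneous polynomial relation of weight $\Delta$ among the
images of $a^1, \ldots, a^N$ in $R_V$. Such a relation is the leading part of
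a null field of $V$. Define $P_n \in \CP$ by
\begin{equation*}
P\Big(\sum_n \al^1_nu^{\Delta_1+n}, \ldots, \sum_n \al^N_nu^{\Delta_N+n}\Big)
= \sum_n P_n\,u^{\Delta+n}.
\end{equation*}
Then $P_n = \sum_{j \ge 0} P_{n,j}$, where $P_{n,j}$ has degree $\Delta - |n|
- j$. Let $I$ be the ideal of $\CP$ generated by all $P_n$, and $I_0$ the
ideal generated by all $P_{n,0}$, where $P$ runs over all such relations.

The zeros of $I$ are the twistor lines from $x$ to $y$, by the
correspondence $\bar a^i \circ \gm = \sum_n \al^i_nu^{\Delta_i+n}$. The
polynomial $P_{n,0}$ consists of those terms of $P_n$ whose lower indices are
all nonpositive or all nonnegative. Hence the zeros of $I_0$ are the pairs
of half lines
\begin{equation*}
\bar a^i \circ \gm_1 = \sum_{n \le 0} \al^i_nu^{\Delta_i+n}, \qquad \bar a^i
\circ \gm_2 = \sum_{n \ge 0} \al^i_nu^{\Delta_i-n}
\end{equation*}
from $x$ and $y$ to a common end point. The pair of constant maps
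corresponds to the origin.

\begin{lem}\label{lem:relations}
$(1)$ If $f \in I_0$ has degree $e$, then $\Phi(f) \in \CH_{e-1}$.

$(2)$ If $\kappa = s$, then $\Phi$ induces a surjection $\CP/I \to
\CH/s^{-1}\CH$.
\end{lem}

\begin{proof}
Let $v \in V$ be obtained from $P$ by replacing each monomial with the
corresponding vector $a^{i_1}_{-1} \cdots a^{i_k}_{-1}\1$. Then $v \in
C_2(V)$. For a monomial $\mu$, insert $v(n)$ into $\bu_\mu$ next to the bar,
on the left if $n \le 0$ and on the right otherwise. The resulting word $\bu$
has $e(\bu) = e$, where $e = \deg\mu + \Delta - |n|$.

Since $v$ is a sum of vectors $b_{-2}c$, rule (i) with $j = 1$ gives $[\bu]
\in \kappa^{-1}\CH_{e-1}$. We may also expand $v(n)$ from the definition of
$v$, by rule (i) with $j = 0$, and apply \eqref{eq:normal-form}. Comparing
the results, we obtain
\begin{equation*}
\sum_{j \ge 0} (s/\kappa)^j\,\Phi(\mu P_{n,j}) \in \kappa^{-1}\CH_{e-1}.
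\end{equation*}
The terms with $j \ge 1$ lie in $\CH_{e-1}$, which proves (1). If $\kappa =
s$, the sum is $\Phi(\mu P_n)$. Hence (2) follows from \eqref{eq:span}.
\end{proof}

We say that $(x,y)$ is good if $x$ is a smooth point of $X$ at which the
bracket is nondegenerate, and the origin is the only zero of $I_0$. By
Proposition \ref{prop:lines} (1), the good pairs contain a dense Zariski open
subset of $X \times X$.

\begin{thm}\label{thm:pairing}
Let $(x,y)$ be good.

$(1)$ The set of twistor lines from $x$ to $y$ is finite and nonempty.

$(2)$ $F(x,y;s)$ is an entire function of $s$ of exponential type. Thus
$G(x,y;\zeta)$ converges for large $|\zeta|$.

$(3)$ $G(x,y;\zeta)$ continues analytically along every path which avoids the
points $-S(\gm)$, where $\gm$ runs over the twistor lines from $x$ to $y$.
\end{thm}

\begin{proof}
By the Nullstellensatz, $I_0$ contains all homogeneous elements of
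sufficiently large degree. Hence $\CP/I$ is finite dimensional. Moreover,
$\CH_e = \CH_{e-1}$ for large $e$ by \eqref{eq:span} and Lemma
\ref{lem:relations} (1). Thus $\CH$ is a finitely generated torsion free
$\Lambda$-module. It is therefore free, and its rank is positive since $F \ne
0$. For $\kappa = s$, it follows from Lemma \ref{lem:relations} (2) that
$\CP/I \ne 0$. This proves (1).

For the other assertions we use the identity
\begin{equation}\label{eq:derivative}
s\frac{d}{ds}\la \bu \ra = \la L(0)\bu \ra + \la \bu L(0) \ra.
\end{equation}
First let $\kappa = 1$. Adding a factor $L(0)$ to a word does not change $e -
d$. Hence $\CH$ is stable under $s\,d/ds$, and a basis $\mathbf{f}$ of $\CH$
satisfies $s\mathbf{f}' = M(s)\mathbf{f}$ with a polynomial matrix $M(s)$.
Formal Laurent solutions of such a system converge for all $s \ne 0$
\cite[Chapter 4]{CL}. Thus every $\la \bu \ra$ converges there.

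Next let $\kappa = s$. Since $x$ is a symplectic point, $E = \sum_i
c_i\xi_{\bar a^i}$ at $x$ for some $c_i \in \C$, where only even generators
occur. On $R_V$, the operators $L(0)$ and $a^i_0 = a^i(1-\Delta_i)$ induce
the derivations $E$ and $\xi_{\bar a^i}$. Hence $\lambda_xL(0) = \sum_i
c_i\lambda_xa^i(1-\Delta_i)$. The commutator of $L(0)$ and $\bu$ is a
multiple of $\bu$, so \eqref{eq:derivative} gives
\begin{equation*}
\frac{d}{ds}[\bu] \in 2\sum_i c_i\,[a^i(1-\Delta_i)\bu] + \C s^{-1}[\bu].
\end{equation*}
Thus $d/ds$ preserves $\CH$ and $s^{-1}\CH$. By \eqref{eq:normal-form}, the
surjection of Lemma \ref{lem:relations} (2) intertwines multiplication by
$2\sum_i c_i\al^i_{1-\Delta_i}$ with $d/ds$. The value of this polynomial at a
twistor line $\gm$ is
\begin{equation*}
2\sum_i c_i\,d\bar a^i(\gm'(0)) = -2\sigma(E, \gm'(0)) = -S(\gm),
\end{equation*}
where $\sigma$ is the symplectic form at $x$. Consequently a basis
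$\mathbf{f}$ of $\CH$ satisfies
\begin{equation}\label{eq:system}
\mathbf{f}' = (M_0 + M_1s^{-1} + \cdots + M_ls^{-l})\,\mathbf{f}, \qquad l
\ge 1,
\end{equation}
and every eigenvalue of $M_0$ is one of the numbers $-S(\gm)$.

The entries of $\mathbf{f}$ converge for $s \ne 0$, and they grow at most
exponentially at infinity by \eqref{eq:system}. Since $F \in \CH$ is a power
series, (2) holds.

Finally, multiply $\mathbf{f}$ by a power of $s$ to obtain a vector
$\mathbf{g}$ of entire functions. This changes only $M_1$ in
\eqref{eq:system}. Multiplying the system by $s^l$ and taking Borel
transforms, we get
\begin{equation*}
(-\partial_\zeta)^l(\zeta\hat{\mathbf{g}}) = \sum_{j=0}^l
M_j(-\partial_\zeta)^{l-j}\hat{\mathbf{g}}.
\end{equation*}
The leading coefficient of this linear system is $\pm(\zeta - M_0)$. Hence
$\hat{\mathbf{g}}$ continues along every path avoiding the eigenvalues of
$M_0$. For large $k$, the series $s^kF$ is a $\C[s]$-linear combination of the
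entries of $\mathbf{g}$. Thus $\partial_\zeta^kG$ continues along these
paths, and so does $G$. This proves (3).
\end{proof}

\section{Branches of $X_V$}\label{Sect:branch}
We keep the assumptions of Section \ref{Sect:null}. Let $\nu : \hX \to X$ be
the normalization. Our aim is to show that each fiber of $\nu$ is a single
point.

The fiber over the vertex has one point for each irreducible component, and
it is dealt with at once. Let $(x,y)$ be a general point of a product $X_1
\times X_2$ of components. By Theorem \ref{thm:pairing} (1), there is a
twistor line from $x$ to $y$. It lies in $X_1$, the only component through
$x$. Hence $y \in X_1$ and $X_2 = X_1$. Thus $X$ is irreducible, in
agreement with \cite[Conjecture 1]{AM}.

The other fibers require the analytic assertions of Theorem
\ref{thm:pairing}. We may assume that $\dim X > 0$, and we regard $X^\circ$
as an open subset of $\hX$ also. Choose a dense Zariski open set $U \subset
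X^\circ \times X^\circ$ of good pairs such that the twistor lines with
$(\gm(0),\gm(\infty)) \in U$ form a finite \'etale covering $Z$ of $U$. This
is possible by Theorem \ref{thm:pairing} (1). The action is a regular
function on $Z$. The next lemma recovers the end point of a line from its
action.

\begin{lem}\label{lem:endpoint}
Let $B \subset X^\circ$ be a coordinate ball with $B \times \{y\} \subset U$.
Let $x \mapsto \gm_x$ be a holomorphic section of $Z$ over $B \times \{y\}$,
and set $S(x) = S(\gm_x)$. If $a \in \C[\hX]$ has weight $\Delta$, then
\begin{equation*}
(\xi_S)^{2\Delta}a = (2\Delta)!\,a(y) \quad \text{on } B.
\end{equation*}
\end{lem}

\begin{proof}
For small $u_0$, the map $u \mapsto \gm_x(u+u_0)$ is a twistor line from $x'
= \gm_x(u_0)$ to $y$. It is close to $\gm_x$, so it is $\gm_{x'}$. Hence
$\gm_x$ is an integral curve of $\xi_S$ near $u = 0$ by Proposition
\ref{prop:lines} (2).

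Both $\gm_x$ and $\gm_x^\dagger$ meet $X^\circ$, and so they lift to $\hX$.
The lifts satisfy $a(\gm_x^\dagger(t)) = t^{2\Delta}a(\gm_x(t^{-1}))$ and
$\gm_x^\dagger(0) = y$. Therefore $a \circ \gm_x$ is a polynomial in which
the coefficient of $u^{2\Delta}$ is $a(y)$. Differentiate it $2\Delta$ times
at $u = 0$.
\end{proof}

We also need a bound for $G$ which is uniform in $y$. It is an inequality of
Bernstein--Walsh type.

\begin{lem}\label{lem:bound}
Let $x$ lie in the first projection of $U$, and let $K \subset X$ be
compact. There is a constant $C$ such that $k!\,|F_k(x,y)| \le C^k$ for all
$k \ge 1$ and $y \in K$.
\end{lem}

\begin{proof}
Set $f_k = k!\,F_k(x,\,\cdot\,)$, so that $f_k(t \cdot y) = t^kf_k(y)$. We
ignore those $k$ for which $f_k = 0$. By homogeneity, it suffices to treat the
set $K$ defined by $|\bar a^i| \le 1$, $1 \le i \le N$. Let $m_k$ be the
maximum of $|f_k|$ on $K$. By Theorem \ref{thm:pairing} (2) and Baire's
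theorem, there are a constant $C_0$ and a nonempty open set $W \subset
X^\circ$ on which $|f_k| \le C_0^k$ for all $k$.

Consider the plurisubharmonic functions $\psi_k = k^{-1}\log(|f_k|/m_k)$ on
a resolution of $X$, which is a connected manifold. They are locally
uniformly bounded above by homogeneity. Each has maximum $0$ on the preimage
of $K$, so no subsequence tends to $-\infty$ locally uniformly. By the
compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{H2}, they
form a relatively compact set in $L^1_{\mathrm{loc}}$. Hence $\sup_W \psi_k$
is bounded below. Since $\sup_W \psi_k \le \log C_0 - k^{-1}\log m_k$, the
assertion follows.
\end{proof}

\begin{thm}\label{thm:main2}
Let $V$ be quasi-lisse and self-dual. Then $X_V$ is unibranch at every
point. Its normalization is a conical symplectic singularity, and the
normalization map is a homeomorphism.
\end{thm}

\begin{proof}
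In view of Theorem \ref{thm:main1}, it remains to show that the finite
surjective map $\nu$ is injective. Let $y \in X$ and $\hat y \in
\nu^{-1}(y)$.

We first attach a finite set of functions to $\hat y$. Choose a morphism
$\tau \mapsto y_\tau$ from a smooth irreducible curve to $\hX$ which sends a
point $0$ to $\hat y$, and a general point into the second projection of $U$.
The pairs $(x,\tau)$ with $(x,\nu(y_\tau)) \in U$ form a dense Zariski open
set. Hence a general point of $X^\circ$ lies in a ball $B$ for which there is
a disc $D$ about $0$ with
\begin{equation*}
(x,y_\tau) \in U \quad \text{for all } x \in B, \ \tau \in D^* = D \setminus
\{0\}.
\end{equation*}

After replacing the coordinate $\tau$ with a root of it, we may assume that
the covering $Z$ splits over $B \times D^*$. The actions of its sections are
holomorphic functions $S_1(x,\tau), \ldots, S_l(x,\tau)$. They are the roots
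of a monic polynomial whose coefficients come from rational functions.
Therefore they are meromorphic along $\tau = 0$. Passing to a smaller ball
and a smaller disc, we may assume that each $S_i$ either is holomorphic on $B
\times D$ or tends to infinity uniformly as $\tau \to 0$. Let $\Sigma(\hat
y)$ be the set of the functions $S_i(\,\cdot\,,0)$ for the $S_i$ of the first
kind. We can arrange that the same ball $B$ serves for all points of
$\nu^{-1}(y)$.

Apply Lemma \ref{lem:endpoint} to $y_\tau$ and let $\tau$ tend to $0$. We
obtain
\begin{equation}\label{eq:recover}
(\xi_S)^{2\Delta}a = (2\Delta)!\,a(\hat y) \quad \text{for } S \in
\Sigma(\hat y), \ a \in \C[\hX]_\Delta.
\end{equation}
Thus any one member of $\Sigma(\hat y)$ determines $\hat y$.

Next, fix $x \in B$. By Lemma \ref{lem:bound}, $G(x,\nu(y_\tau);\zeta)$ is
holomorphic in $(\tau,\zeta)$ for small $|\tau|$ and large $|\zeta|$. We
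claim that $G(x,y;\zeta)$ continues from large $|\zeta|$ along every path
avoiding the points $-S(x)$, $S \in \Sigma(\hat y)$.

Cover such a path by a finite chain of discs whose closures avoid these
points, each having its center in the preceding one. If $D$ is small enough,
the discs avoid $-S_i(x,\tau)$ for all $i$ and all $\tau \in D^*$. Let $Q$ be
one of the discs. Suppose that $G$ has been continued holomorphically to the
product of $D$ and a neighborhood of the center of $Q$. For each $\tau \in
D^*$, it extends to $Q$ by Theorem \ref{thm:pairing} (3). By Hartogs' lemma
\cite[Lemma 2.2.11]{H1}, the extension is holomorphic on $D^* \times Q$. In
its Laurent expansion in $\tau$, the coefficients of negative powers vanish
near the center of $Q$, hence on all of $Q$. So it is holomorphic on $D
\times Q$. The claim follows by induction along the chain.

The series $G(x,y;\zeta) = \zeta^{-1} + \cdots$ converges on a maximal domain
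$|\zeta| > \rho$, where $\rho \ge 0$. It has a singular point $\zeta_0$ with
$|\zeta_0| = \rho$. This is so for $\rho = 0$ also, because the coefficient
of $\zeta^{-1}$ is nonzero. By the claim, $\zeta_0 = -S(x)$ for some $S \in
\Sigma(\hat y)$.

Now $\zeta_0$ was chosen in terms of $x$ and $y$ alone. Hence, if $\hat y'$
is another point of $\nu^{-1}(y)$, then
\begin{equation*}
\prod_{S \in \Sigma(\hat y)} \ \prod_{S' \in \Sigma(\hat y')} \big(S(x) -
S'(x)\big) = 0 \quad \text{for all } x \in B.
\end{equation*}
Since $B$ is connected, one of the factors vanishes identically. It follows
from \eqref{eq:recover} that $\hat y = \hat y'$.
\end{proof}

If $V$ is simple but not self-dual, a point of $X_V$ gives a Whittaker vector
only in the completion of the contragredient module, and the proof does not
apply. We expect the conclusion to remain true.

\begin{conjecture}
The associated variety of every simple quasi-lisse $V$ is unibranch.
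\end{conjecture}

\section{Case of affine vertex algebras}\label{Sect:affine}
Let $\g$ be a simple Lie algebra and $L(k,0)$ its simple affine vertex
operator algebra of level $k \ne -h^\vee$. It is self-dual, for $L(1)$
annihilates its weight one subspace. It is quasi-lisse exactly when
$X_{L(k,0)}$ is contained in the nilpotent cone. The levels for which this
happens are listed in \cite{ADS}, and many of them are not admissible.

For a nilpotent element $f \in X_{L(k,0)}$, let $H_f(L(k,0))$ be the quantized
Drinfeld--Sokolov reduction. Its associated variety is the intersection of
$X_{L(k,0)}$ with the Slodowy slice at $f$ \cite{A2}. For a nilpotent orbit
closure, the number of irreducible components of this intersection equals the
number of branches at $f$ \cite[Section 3.3]{AM}. Moreover, an orbit closure
in $so_{2n+1}$ or $sp_{2n}$ is normal if it is unibranch \cite[Theorem
1]{KP}. Theorem \ref{thm:main2} therefore extends the case by case
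verification of \cite{AM} to all quasi-lisse noncritical levels.

\begin{thm}\label{thm:affine}
Suppose that $k \ne -h^\vee$ and that $L(k,0)$ is quasi-lisse.

$(1)$ $X_{L(k,0)}$ is a unibranch nilpotent orbit closure. It is normal if
$\g$ is of type $B$ or $C$.

$(2)$ The associated variety of $H_f(L(k,0))$ is irreducible for every $f
\in X_{L(k,0)}$.
\end{thm}

\begin{rmk}
Theorem \ref{thm:main2} is also an obstruction. The closures of the orbits
$C_3$ and $C_3(a_1)$ in type $F_4$, and of $A_4$, $2A_2$ and $A_2+A_1$ in
type $E_6$, have branches \cite[Section 3.3]{AM}. Hence none of these
Poisson varieties is the associated variety of a self-dual $V$, affine or
not.
\end{rmk}

\begin{rmk}\label{rmk:G2}
One cannot replace unibranch by normal in Theorem \ref{thm:main2}. Let $\g$
be of type $G_2$ and $k = -3/2$, an admissible level with denominator $2$.
Then $X_{L(k,0)}$ is the closure of the eight dimensional orbit $\tilde A_1$
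\cite{A2}, which is not normal \cite{LS}.
\end{rmk}

\end{document}
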